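# Learning Gaussian polytopes with a reject option and under bounded noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider classification with standard Gaussian covariates in $\mathbb R^d$, where the benchmark is the best polytope with $m$ facets and Gaussian measure at least $v$. Suppose that a decision may be withheld at cost $(1-p)/2$. We show that, for arbitrary labels, the risk of the benchmark can be matched up to $\varepsilon$, with leading constant one, in time $d^{\mathrm{poly}(\log(m/\varepsilon),1/p,1/v)}$. It follows that such polytopes can be learned to the Bayes error under Massart noise in quasi-polynomial time. The best earlier bound was exponential in $1/\varepsilon^2$. The proof rests on a new property of the near-maximizers of finitely many affine functions of a Gaussian vector. For statistical query algorithms, the exponent must grow polynomially in each of $\log(1/\varepsilon)$, $1/p$ and $1/v$.

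*Keywords:* classification with a reject option; computational learning theory; intersections of halfspaces; Massart noise; oracle inequalities.

## 1. Introduction

We observe independent copies of a pair $(X,Y)$ in $\mathbb R^d\times\{-1,+1\}$, where $X$ has the standard Gaussian distribution $\gamma$, and we write $\eta(x)=\mathbb P\{Y=1\mid X=x\}$. An intersection $K$ of $m$ halfspaces defines the classifier $h_K=2\cdot 1_K-1$. The labels have bounded, or Massart, noise [16] if, for some $\beta\in(0,1]$,
$$h_K(x)\{2\eta(x)-1\}\ge\beta\qquad\text{for all }x.\tag{1.1}$$
Polynomially many observations then determine $h_K$ up to error $\varepsilon$. The question is how much computation this takes.

For $m=1$ the answer is known. Halfspaces through the origin can be learned in polynomial time [1, 12], and general halfspaces in time $d^{O(\log(1/\varepsilon))}$, which is optimal for statistical query algorithms [9]. For general $m$, the available method is polynomial regression [14], whose cost was recently reduced to $d^{\tilde O(\log m/\varepsilon^2)}$ in [18]. Faster methods are known for homogeneous noise and few facets [8] and for one-sided models [7]. The approximation schemes of [10] lose a factor times the optimal risk, which under (1.1) is typically of constant order. To our knowledge, no bound quasi-polynomial in $1/\varepsilon$ was known under (1.1), even for $m=2$.

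We obtain such a bound from a result that assumes nothing about the labels. Following [5], we allow a decision to be withheld at cost $(1-p)/2$, where $0<p<1$. A rule $g:\mathbb R^d\to[-1,1]$ reports $\operatorname{sgn}g(x)$ with probability $|g(x)|$ and withholds otherwise. With $z_-=\max(-z,0)$, its risk is
$$R(g)=\mathbb E[\ell(Yg(X))],\qquad \ell(z)=\frac{1-p}{2}(1-|z|)+z_- .$$
For a classifier $h$ with values $\pm1$, this is $\mathbb P\{h(X)\neq Y\}$. Rules that may reject are known to compete at fast statistical rates with classifiers that may not [4, 20], but the procedures used there are not computationally efficient.

For $0<v\le1$, let $\mathcal H(m,v)$ be the set of classifiers $h_K$ such that $K$ is an intersection of at most $m$ closed halfspaces and contains a ball of radius $v$ whose center has norm at most $1/v$. By Lemma A.1(a), the ball exists whenever $\gamma(K)\ge v$. Our main result is a procedure that achieves
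$$R(\hat g)\le\inf_{h\in\mathcal H(m,v)}\mathbb P\{h(X)\ne Y\}+\varepsilon\qquad\text{in time }(2d)^{\mathrm{poly}(\log(m/\varepsilon),1/p,1/v)}.$$
Under (1.1), the choice $p=\beta/2$ recovers $h_K$. The time is quasi-polynomial even when $m$ and $1/\varepsilon$ are polynomial in $d$. The polynomial in the exponent has a large degree, which we have not tried to reduce, and the output need not be a polytope.

The procedure minimizes the generalized hinge risk of [3] over a sequence of dictionaries. Its oracle inequality has the distance $\|g-h\|_1$ on the left-hand side. Hence each fitted rule $g$ is either as good as $h$ already, or so close to $h$ that it can be used to build a better dictionary. A similar alternative drives the active learner of [20]. Successive localization goes back to [2, 6], and successive enlargement of a subspace is used in [8]. With many facets, one subspace is no longer enough. We keep a list of subspaces of polylogarithmic dimension and show that, near most points, one of them captures the polytope.

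Section 2 develops this approximation theory. Section 3 describes the procedure and proves the main result, and Section 4 gives lower bounds. The geometric tools are proved in the two appendices.

## 2. Properties of the target classifier

Fix $\varepsilon,\delta\in(0,1/2)$ and set
$$L=\Bigl\lceil\frac{C_0}{pv}\log\frac{m}{\varepsilon\delta}\Bigr\rceil,\qquad\sigma=L^{-81},\qquad\iota=e^{-L/2}.\tag{2.1}$$
The letters $C$ and $c$ denote absolute constants. The absolute constant $C_0$ is chosen last and is sufficiently large. In particular, $L\ge C_0$, $\min(p,v)\ge C_0/L$ and $\iota\le L^{-100}\varepsilon\delta$. We call a quantity *negligible* if it is at most $(mL)^Ce^{-L}$, in which case it is at most $\iota$. The orthogonal projection onto a subspace $U$ is denoted by $\Pi_U$.

Fix $h=h_K\in\mathcal H(m,v)$. Write $K=\{\max_iF_i\le0\}$, where the $F_i$ are affine with unit gradients $\nu_i$. There is a point $o$ with $|o|\le1/v$ and $F_i(o)\le-v$ for all $i$. We decompose
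$$X=W+\sigma G,\qquad W\sim N(0,(1-\sigma^2)I),\quad G\sim N(0,I),$$
with $W$ and $G$ independent. Our first observation is that the facets near $W$ have a common outward direction.

**Lemma 2.1.** *There are a set $\Omega$ of at most $\exp(L^4)$ unit vectors, a measurable $\omega=\omega(W)\in\Omega\cup\{0\}$ and a sign $H=H(W,G)$ such that $\mathbb P\{H\neq h(X)\}\le\iota$ and the following holds. If $\omega=0$, then $H=h(W)$. If $\omega\ne0$, then $I_\omega=\{i:\nu_i\cdot\omega\ge L^{-3}\}$ is non-empty, and $H=1$ exactly when $\max_{i\in I_\omega}F_i(X)\le0$.*

*Proof.* Put $\omega=0$ if $|\max_iF_i(W)|>\sigma L$. Otherwise, every index in $I=\{i:F_i(W)\ge-\sigma L\}$ is within $2\sigma L$ of the maximum.

Apply Proposition A.2 to $W/\sqrt{1-\sigma^2}$, with $q=L$ and $w=2\sigma L$. It gives a fixed family of at most $\exp(L^3)$ subspaces of dimension at most $L^3$. Outside an event of negligible probability, one member $S$ satisfies $\operatorname{dist}(\nu_i,S)\le4\sigma L^{10}$ for all $i\in I$. By a union bound over the family, we may also assume that
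$$|\Pi_SW|\le L^2,\qquad|W\cdot\Pi_{S^\perp}\nu_i|\le L^2\operatorname{dist}(\nu_i,S)\quad\text{for all }i.$$
On the exceptional event, put $\omega=0$. Otherwise, for $i\in I$,
$$\nu_i\cdot\Pi_S(W-o)\ge v-\sigma L-8\sigma L^{12}\ge v/2,\qquad|\Pi_S(W-o)|\le2L^2 .$$
Thus some unit vector of $S$ has inner product at least $2L^{-3}$ with every $\nu_i$, $i\in I$.

Let $\omega$ be the nearest point to it in a fixed $L^{-3}$-net of the unit sphere of $S$. Then $I\subset I_\omega$, and all the nets together have at most $\exp(L^4)$ points. Outside the exceptional event, $H=h(X)$ whenever $\max_i|\nu_i\cdot G|\le L$. ∎

For a subspace $U$, let $\mathcal B_U$ be the $\sigma$-field generated by $(W,\Pi_UG)$. Let $\mathcal A_U\subset\mathcal B_U$ be the one generated by $(W,\Pi_{U\cap\omega^\perp}G)$. Both increase with $U$.

**Definition 2.2 (Selector).** A selector is a random subspace $\mathbf U=\mathbf U(W,G)$, with finitely many values, such that $\{\mathbf U=U\}\in\mathcal A_U$ for every $U$. Its residual variance is
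$$\Theta(\mathbf U)=\sum_U\mathbb E\bigl[1\{\mathbf U=U\}\operatorname{Var}(H\mid\mathcal B_U)\bigr].$$

A selector may not use the position of $G$ along $\omega$, which prevents it from concentrating on thin slices of $K$. Selectors depend on $K$ and appear only in the analysis.

Let $Z\sim N(0,I)$ be independent of $(W,G)$. For $0<s\le1$, define
$$G^{U,s}=\Pi_UG+\Pi_{U^\perp}\bigl(\sqrt{1-s^2}\,G+sZ\bigr),\qquad H^{U,s}=H(W,G^{U,s}).$$
For a selector $\mathbf U$, the pair $(W,G^{\mathbf U,s})$ has the same law as $(W,G)$ and gives the same value of $\mathbf U$. The point of the next result is that both bounds are proportional to $\Theta(\mathbf U)$, with constants that do not depend on the selector.

**Proposition 2.3.** *There is a family $\mathcal F$ of at most $\exp(L^{14})$ subspaces, each of dimension at most $L^{14}$, such that every selector $\mathbf U$ has the following properties.*

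*(a) For $s\le L^{-7}$, we have $\mathbb P\{H\ne H^{\mathbf U,s}\}\le sL^6\,\Theta(\mathbf U)+\iota$.*

*(b) There is a random $\mathbf S\in\mathcal F$ such that $\{\mathbf U=U,\mathbf S=S\}\in\mathcal A_U$ for all $U,S$, and $\Theta(\mathbf U+\mathbf S)\le L^{-33}\Theta(\mathbf U)+\iota$.*

*Proof.* We work on $\{\mathbf U=U\}$ and condition on $\mathcal A_U$. The case $\omega=0$ contributes nothing, so assume that $\omega\neq0$. The remaining randomness is the standard Gaussian vector $\Pi_DG$, where $D=U^\perp+\mathbb R\omega$. For $i\in I_\omega$, put
$$F_i^\omega=\frac{F_i}{\nu_i\cdot\omega},\qquad a_i=\nabla F_i^\omega,\qquad r_i=|\Pi_{U^\perp}a_i|,$$
so that $a_i\cdot\omega=1$ and $r_i\le|a_i|\le L^3$. Define
$$E_t=\{F_i^\omega(X)\le\sigma tr_i\text{ for all }i\in I_\omega\},\qquad V=\mathbb E[\operatorname{Var}(H\mid\mathcal B_U)\mid\mathcal A_U].$$
Then $E_0=\{H=1\}$, and Lemma B.1 gives
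$$\mathbb P\{E_t\setminus E_{-t}\mid\mathcal A_U\}\le CtL^4V+Cme^{-L},\qquad0<t\le L^{-5}.\tag{2.2}$$

Outside an event of negligible conditional probability, $|a_i\cdot(G^{U,s}-G)|\le2sLr_i$ for all $i$. In that case $H\ne H^{U,s}$ implies $E_{2sL}\setminus E_{-2sL}$. Part (a) follows from (2.2) on taking expectations.

For (b), let $r$ range over the numbers $2^{-j}L^3\ge e^{-2L}$, $j\ge0$. There are at most $4L$ of them. For every possible $\omega$ and every $r$, apply Proposition A.2 to the functions $F_i^\omega(X)$, $i\in I_\omega$, with $q=2L^4$ and $w=\sigma L^5r$. Call the resulting family $\mathcal S_{\omega,r}$. Let $\mathcal F$ consist of all sums $\sum_rS_r$, where $\omega$ is common to the terms and each $S_r$ is $\{0\}$ or belongs to $\mathcal S_{\omega,r}$. This family has the stated size and dimension.

Call an outcome *regular* if the following three conditions hold:

- $X$ satisfies the conclusions of all these applications of Proposition A.2;
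- $|F_i(X)|>e^{-2L}$ for all $i$;
- $|(a_j-a_i)\cdot\Pi_DG|\le L|\Pi_D(a_j-a_i)|$ for all $i,j\in I_\omega$.

The first two conditions do not involve $\mathbf U$, and the third fails with negligible conditional probability. Irregular outcomes therefore have negligible total probability.

We claim that
$$|\Pi_D(a_j-a_i)|\le6L^3r\qquad\text{whenever }r_i,r_j\le r.\tag{2.3}$$
This is clear for $r\ge1/2$. Otherwise, $1=a_i\cdot\omega\le L^3|\Pi_U\omega|+1/2$. Moreover, $(a_j-a_i)\cdot\omega=0$ gives $|(a_j-a_i)\cdot\Pi_U\omega|\le2r$. The component of $a_j-a_i$ along $\Pi_U\omega$ thus has length at most $4L^3r$, and (2.3) follows.

Now fix the conditioning variables, and consider only outcomes that agree with them. For each $r$ choose, if possible, a regular outcome $x_r$ at which some index $i$ maximizing $F_i^\omega$ has $r_i\in(r/2,r]$. Let $S_r\in\mathcal S_{\omega,r}$ be the subspace provided at $x_r$, or $\{0\}$ if there is no such outcome. Put $S=\sum_rS_r$.

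Suppose that $j$ is a maximizing index at some regular outcome, and that $r_j\in(r/2,r]$. At that outcome $F_j^\omega\ge F_i^\omega$. By (2.3) and regularity,
$$F_j^\omega(x_r)\ge F_i^\omega(x_r)-12\sigma L^4r\ge F_i^\omega(x_r)-\sigma L^5r .$$
So $j$ is a near-maximizer at $x_r$, and
$$\operatorname{dist}(a_j,S)\le(2L^4)^9\sigma L^5r\le\sigma L^{42}r_j.\tag{2.4}$$

Let $G'=G^{U+S,1}$ and $H'=H(W,G')$. Suppose that both outcomes are regular and that $|a_j\cdot(G'-G)|\le2L\operatorname{dist}(a_j,U+S)$ for all $j$. The latter fails with negligible conditional probability. If $H=1$ and $H'=-1$, then a maximizing index $j$ at $W+\sigma G'$ satisfies
$$-2\sigma L\operatorname{dist}(a_j,U+S)<F_j^\omega(X)\le0 .$$
The second regularity condition forces $r_j>e^{-2L}$. By (2.4), the event $E_0\setminus E_{-t}$ then occurs with $t=2\sigma L^{43}=2L^{-38}$. Using (2.2), we find that
$$\begin{aligned}\mathbb E[\operatorname{Var}(H\mid\mathcal B_{U+S})\mid\mathcal A_U]&=4\,\mathbb P\{H=1,H'=-1\mid\mathcal A_U\}\\&\le CL^{-34}V+8\,\mathbb P\{\text{irregular}\mid\mathcal A_U\}+Cme^{-L}.\end{aligned}$$
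Let $\mathbf S$ be the first member of $\mathcal F$ that minimizes the left-hand side, and take expectations. ∎

Given $U$, choose an orthonormal basis of $\mathbb R^d$ adapted to $U\oplus U^\perp$. Let $\mathcal D(U)$ be the set of normalized Hermite polynomials in this basis that have total degree at most $e^{5L}$ and degree at most $L^{260}$ in the coordinates of $U^\perp$. The *dictionary* of a finite list $\mathcal U$ of subspaces is the union of the sets $\mathcal D(U)$, $U\in\mathcal U$, with repetitions kept. The next proof uses smoothing followed by truncation, as in [13, 18].

**Theorem 2.4.** *Suppose that a selector $\mathbf U$ takes at most $\exp(L^{15})$ values, all in $\mathcal U$. Then some linear combination $f$ of the dictionary of $\mathcal U$, with coefficients in $[-1,1]$, satisfies*
$$\|f-h\|_1\le2L^{-35}\Theta(\mathbf U)+C\iota .$$

*Proof.* Take $s=L^{-41}$ and $f_U(X)=\mathbb E[1\{\mathbf U=U\}H^{U,s}\mid X]$. Lemma 2.1 and Proposition 2.3(a) give
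$$\Bigl\|\sum_Uf_U-h\Bigr\|_1\le2L^{-35}\Theta(\mathbf U)+4\iota .$$

The variable $1\{\mathbf U=U\}H^{U,s}$ is a function of $(W,G^{U,s})$. Given this pair, $\Pi_UX$ is known and $\Pi_{U^\perp}X$ is Gaussian with covariance $\sigma^2s^2I$. By Mehler's formula and duality, the part of $f_U$ of degree above $k=L^{260}$ in $U^\perp$ has $L_2$ norm at most
$$(1-\sigma^2s^2)^{k/2}\le\exp(-L^{16}/2).$$

Next, apply the Ornstein–Uhlenbeck operator $P_\rho$ with $\rho=1-e^{-4L}$. It is an $L_1$ contraction, and a union bound over the facets gives $\|P_\rho h-h\|_1\le Cme^{-2L}$. The part of $P_\rho f_U$ of total degree above $e^{5L}$ has norm at most $\exp(-e^L)$.

Let $f$ be the sum over $U$ of the projections of $P_\rho f_U$ onto the span of $\mathcal D(U)$. The total truncation error is negligible. The coefficients lie in $[-1,1]$ because $|f_U|\le1$. ∎

## 3. Empirical generalized hinge risk minimizers over adaptive dictionaries

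We use the generalized hinge loss of [3], tuned to a cost halfway between $(1-p)/2$ and $1/2$:
$$\phi(z)=\frac{2-p}{4}(1-z)_++\frac p2\,z_- .$$
It is convex and 1-Lipschitz. For a dictionary $f_1,\dots,f_M$ with $\|f_j\|_2=1$, write $\mathsf f_\lambda=\sum_j\lambda_jf_j$. Let $\hat\lambda$ minimize, up to an error $\iota$,
$$\frac1n\sum_{i=1}^n\phi(Y_i\mathsf f_\lambda(X_i))\qquad\text{subject to }\|\lambda\|_{\ell_1}\le M.\tag{3.1}$$
As in [21], this is a linear program. The *fitted rule* is $\mathsf f_{\hat\lambda}$ truncated to $[-1,1]$. The next proof adapts to this convex problem the midpoint argument used in [4, 20].

**Proposition 3.1.** *If $n\ge16M^3\iota^{-4}$, then with probability at least $1-\iota$ the fitted rule $g$ satisfies, for every classifier $h$,*
$$R(g)+\frac p4\|g-h\|_1\le R(h)+\min_{\|\lambda\|_{\ell_1}\le M}\|\mathsf f_\lambda-h\|_1+6\iota .$$

*Proof.* Write $f=\mathsf f_{\hat\lambda}$. The kink of $\phi$ at zero gives, for $y=\pm1$,
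$$2\phi\bigl(y(f+h)/2\bigr)\le\phi(yf)+\phi(yh)-\frac p2(gh)_- .$$
We also have
$$\phi(yf)\ge\phi(yg)=\ell(yg)+\frac p4(1-|g|),\qquad\phi(yh)=\ell(yh),\qquad|g-h|=1-|g|+2(gh)_- .$$
Combining these relations yields
$$\ell(yg)+\frac p4|g-h|\le\ell(yh)+2\bigl\{\phi(yf)-\phi\bigl(y(f+h)/2\bigr)\bigr\}.\tag{3.2}$$

Let $\Delta$ be the largest absolute difference between the empirical and population $\phi$-risks over $\|\lambda\|_{\ell_1}\le M$. Symmetrization and contraction [15] give $\mathbb E\Delta\le4M\sqrt{M/n}\le\iota^2$. Hence $\Delta\le\iota$ with probability at least $1-\iota$.

If $\lambda$ is feasible, then so is $(\hat\lambda+\lambda)/2$. The expectation of the term in braces in (3.2) is therefore at most $3\iota+\|\mathsf f_\lambda-h\|_1/2$. ∎

We now use a fitted rule to enlarge the list. Put $s=L^{-7}$. A *probe* of $g$ for $U$ is obtained by simulating one pair $(W,G)$ and averaging the vector
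$$g(W+\sigma G^{U,s})\,\Pi_{U^\perp}Z$$
over $\lceil de^L\rceil$ independent copies of $Z$.

To *refine* a list $\mathcal U$ by $g$, draw $\lceil\exp(2L^{16})\rceil$ independent probes for each $U\in\mathcal U$. The new list consists of all subspaces spanned by some $U\in\mathcal U$ together with at most $L^{30}$ of its probes. No labels are used in this step.

**Proposition 3.2.** *Let $\mathbf U$ be a selector with at most $\exp(L^{15})$ values, all in $\mathcal U$. Suppose that, for some $\theta\ge L^{50}\iota$,*
$$\Theta(\mathbf U)\le\theta,\qquad\|g-h\|_1\le L^{-33}\theta .$$
*Then, with probability at least $1-\iota$, the refined list contains all the values of a selector $\mathbf U'$ with $\Theta(\mathbf U')\le\theta/2$. The number of values increases by a factor of at most $\exp(L^{14})$.*

*Proof.* Take $\mathbf S$ from Proposition 2.3(b). On $\{\mathbf U=U,\mathbf S=S\}$, put $H_0=\mathbb E[H\mid\mathcal B_U]$ and $H_1=\mathbb E[H\mid\mathcal B_{U+S}]$. Then $\|H-H_1\|_2^2\le2L^{-33}\theta$. For a function $\psi$ of $(W,G)$, define
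$$T\psi=\mathbb E[\psi(W,G^{\mathbf U,s})\mid W,G],\qquad\Gamma\psi=\mathbb E[\psi(W,G^{\mathbf U,s})\,\Pi_{\mathbf U^\perp}Z\mid W,G].$$
Both maps are $L_2$ contractions, the second by Bessel's inequality.

Put $y=\Gamma H_1$. Then $y\in\Pi_{\mathbf U^\perp}\mathbf S$ and $|y|\le1$. Since $\Gamma H_0=0$, we also have $\|y\|_2\le\sqrt\theta$. If $b$ is a probe for $\mathbf U$ built on the same pair $(W,G)$, then
$$\|b-y\|_2\le e^{-L/2}+\|g-h\|_2+\|h(X)-H\|_2+\|H-H_1\|_2\le L^{-16}\sqrt\theta.\tag{3.3}$$

Let $\zeta=L^{-8}$. For each value $U$ and each $S\in\mathcal F$, fix a $\zeta$-net $\Xi_{U,S}$ of the unit sphere of $\tilde S=\Pi_{U^\perp}S$. There are at most $\exp(2L^{15})$ pairs $(U,\xi)$ with $\xi$ in one of these nets. Call such a pair *frequent* if a probe for $U$ has direction within $3\zeta$ of $\xi$ with probability at least $\exp(-L^{16})$. With probability at least $1-\iota$, the refinement draws such a probe for every frequent pair. Fix draws for which this happens.

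For each $(U,S)$, build a subspace $E$, starting from $\{0\}$. As long as some frequent $\xi\in\Xi_{U,S}$ has $\operatorname{dist}(\xi,E)>4\zeta$, add its probe to $E$. Each step increases $|\Pi_E\xi|^2$, and hence $\operatorname{tr}(\Pi_{\tilde S}\Pi_E)$, by at least $7\zeta^2$. This trace is at most $L^{14}$, so there are at most $L^{30}$ steps. Put $\mathbf U'=U+E$ on $\{\mathbf U=U,\mathbf S=S\}$. This is a selector with the stated number of values, all in the refined list.

We now bound $\operatorname{dist}(y,\mathbf U')$. If $|b-y|\ge\zeta|y|$, it is at most $|b-y|/\zeta$. Otherwise, some $\xi\in\Xi_{\mathbf U,\mathbf S}$ is within $\zeta$ of the direction of $y$ and within $3\zeta$ of the direction of $b$. If $\xi$ is frequent, then $\operatorname{dist}(y,\mathbf U')\le5\zeta|y|$. The remaining case has probability at most $\exp(2L^{15}-L^{16})\le\iota$. By (3.3),
$$\|\operatorname{dist}(y,\mathbf U')\|_2\le7L^{-8}\sqrt\theta .$$

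The gradient of $TH_1$ with respect to $\Pi_{\mathbf U^\perp}G$ is $s^{-1}\sqrt{1-s^2}\,y$. On each event $\{\mathbf U=U,\mathbf S=S\}$, apply the Gaussian Poincaré inequality conditionally on $\mathcal B_{U+E}$. This gives
$$\Theta(\mathbf U')^{1/2}\le\|H-TH\|_2+\|H-H_1\|_2+s^{-1}\|\operatorname{dist}(y,\mathbf U')\|_2 .$$
By Proposition 2.3(a), the first term is at most $2(\theta/L+\iota)^{1/2}$. The right-hand side is thus at most $C\sqrt{\theta/L}\le\sqrt{\theta/2}$. ∎

The procedure is as follows. Put $J=\lceil\log_2(1/\varepsilon)\rceil$, and let $\mathcal U_0$ contain only the subspace $\{0\}$.

1. For $j=0,\dots,J$, compute the fitted rule $g_j$ for the dictionary of $\mathcal U_j$, using $\lceil16M^3\iota^{-4}\rceil$ new observations. If $j<J$, refine $\mathcal U_j$ by $g_j$ to obtain $\mathcal U_{j+1}$.
2. With $N=\lceil4/\varepsilon\rceil$, form the rules $\operatorname{sgn}(g_j)1\{|g_j|>i/N\}$ for $0\le j\le J$ and $0\le i<N$. Return the rule $\hat g$ with the smallest empirical risk on $\lceil CL/\varepsilon^2\rceil$ new observations.

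We count arithmetic operations on real numbers and draws of Gaussian variables at unit cost.

**Theorem 3.3.** *Let $X$ be standard Gaussian and let $\eta$ be arbitrary. With probability at least $1-\delta$, the procedure uses at most $(2d)^{L^{262}}$ observations and operations, with $L$ given by (2.1), and returns $\hat g:\mathbb R^d\to\{-1,0,1\}$ such that*
$$R(\hat g)\le\inf_{h\in\mathcal H(m,v)}\mathbb P\{h(X)\ne Y\}+\varepsilon .$$

*Proof.* Fix $h$ within $\varepsilon/4$ of the infimum, and put $\theta_j=2^{-j}$. Note that $J\le L$ and $\theta_J\ge L^{50}\iota$.

Call stage $j$ *active* if $\mathcal U_j$ contains the values of a selector with at most $\exp(jL^{14})$ values and residual variance at most $\theta_j$. Stage $0$ is active. At an active stage, Theorem 2.4 and Proposition 3.1 give, with conditional probability at least $1-\iota$,
$$R(g_j)+\frac p4\|g_j-h\|_1\le R(h)+3L^{-35}\theta_j.\tag{3.4}$$
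If $\|g_j-h\|_1>L^{-33}\theta_j$, then (3.4) implies $R(g_j)\le R(h)$. Otherwise, by Proposition 3.2, the next stage is active with conditional probability at least $1-\iota$. If stage $J$ is active, then (3.4) gives $R(g_J)\le R(h)+\varepsilon/4$. Hence, with probability at least $1-2(J+1)\iota$, some $g_j$ has risk at most $R(h)+\varepsilon/4$.

The average of the $N$ thresholded versions of $g_j$ has the sign of $g_j$ and is within $1/N$ of it. The loss $\ell$ is 1-Lipschitz and affine on each side of zero. One of these versions therefore has risk at most $R(g_j)+\varepsilon/4$. By Hoeffding's inequality, the final selection loses at most $\varepsilon/4$ more, with probability at least $1-\delta/2$.

It remains to bound the cost. Each list has at most $\exp(L^{48})$ members, of dimension at most $L^{31}$, so $M\le(2d)^{L^{261}}$. At each stage, $n^{-1}\sum_{i,j}f_j(X_i)^2\le M/\iota$ with probability at least $1-\iota$. The projected subgradient method then solves (3.1) to accuracy $\iota$ in $(M/\iota)^C$ operations. The other steps cost at most $(2d)^{CL^{261}}$. The total probability of failure is at most $3(J+1)\iota+\delta/2\le\delta$. ∎

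Under bounded noise, the reject option disappears from the conclusion.

**Corollary 3.4.** *Suppose that (1.1) holds with $h_K\in\mathcal H(m,v)$. Then, with probability at least $1-\delta$, one can compute in time*
$$(2d)^{\mathrm{poly}(\log(m/(\varepsilon\delta)),\,1/\beta,\,1/v)}$$
*a classifier $\hat h$ with $\mathbb P\{\hat h(X)\ne h_K(X)\}\le\varepsilon$. In particular, its error exceeds the Bayes error by at most $\varepsilon$.*

*Proof.* Take $p=\beta/2$. For every rule $g$,
$$R(g)-R(h_K)=\frac12\mathbb E[(2\eta-1)(h_K-g)]-\frac p2\mathbb E[1-|g|]\ge\frac\beta4\|g-h_K\|_1 .$$
Apply Theorem 3.3 with $\beta\varepsilon/4$ in place of $\varepsilon$, and replace each rejection by $+1$. ∎

## 4. Lower bounds

A statistical query algorithm with tolerance $\tau$ sees the distribution only through expectations of functions with values in $[-1,1]$, each reported up to an error $\tau$. Two features of our bound are already known to be necessary in this model.

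First, the exponent must be at least of order $\log(1/\varepsilon)$, even for a single halfspace and constant $\beta$ [9]. Second, replacing rejections by coin tosses increases the risk by at most $p/2$. The lower bound of [11] for agnostic learning of halfspaces therefore forces an exponent at least of order $p^{-2}$ when $\varepsilon\le p$.

We use the moment-matching method of [11] to show that the dependence on $v$ cannot be removed either.

**Proposition 4.1.** *Let $k\ge1$ be an integer, let $v=1/(35k^2)$ and let $d\ge C$. Consider a statistical query algorithm with tolerance $\tau\ge2d^{-(k+1)/8}$. Suppose that, whenever (1.1) holds with $\beta=1/4$ and $h_K\in\mathcal H(2,v)$, it returns $\hat h$ with $\mathbb P\{\hat h(X)\neq h_K(X)\}<v/2$ with probability at least $1/2$. Then it makes at least $c\tau^2\exp(c\sqrt d)$ queries.*

*Proof.* Let $\xi\sim N(0,1)$, and let $P$ be a polynomial of degree at most $k$. Markov's inequality for $P'$ gives $\max_{[-1,1]}|P|\le2k^2\int_{-1}^1|P|$. Hence
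$$\mathbb E\bigl[|P(\xi)|1\{|\xi|\le v\}\bigr]\le\tfrac15\,\mathbb E|P(\xi)| .$$
By the Hahn–Banach theorem, there is a function $\psi$ that equals $1$ on $[-v,v]$, satisfies $|\psi|\le1/4$ elsewhere, and is orthogonal to every such $P$. For a unit vector $w$, the choice $2\eta(x)-1=\psi(w\cdot x)-1/2$ satisfies (1.1) with $\beta=1/4$ and $K=\{|w\cdot x|\le v\}$.

Choose $N\ge\exp(c\sqrt d)$ unit vectors whose pairwise inner products are at most $d^{-1/4}$ in absolute value. The corresponding slabs differ pairwise in Gaussian measure at least $v$, so a successful output identifies $w$.

The functions $\psi(w\cdot x)$ have norms at most $1$ and pairwise inner products at most $d^{-(k+1)/4}\le\tau^2/2$. Compare the expectation of a query with its value under $2\eta-1\equiv-1/2$. If the difference exceeds $\tau$ for $N'$ of the vectors, then the Cauchy–Schwarz inequality gives
$$(N'\tau)^2\le N'+(N'\tau)^2/2 .$$
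Counting both signs, the reference value is a valid answer for all but $4/\tau^2$ vectors. An algorithm with $Q$ queries thus succeeds, for a random $w$, with probability at most $(1+4Q/\tau^2)/N$. ∎

## Appendix A: Near-maximizers of affine functions of a Gaussian vector

We use Prékopa's theorem [19], which states that marginals of log-concave functions are log-concave. We also use the standard bound $\|\xi\|_2\le C\|\xi\|_1$ for a real random variable $\xi$ with a log-concave law. We first show that a slight contraction of a polyhedron retains half of its measure, at a scale that does not depend on $d$.

**Lemma A.1.** *Let $Q$ be an intersection of at most $M$ halfspaces with $\gamma(Q)\ge e^{-\Lambda}$, where $\Lambda\ge1+\log M$. Let $o$ and $\Sigma$ be the mean and covariance of $X$ given $X\in Q$. Put $Q_t=o+(1-t)(Q-o)$.*

*(a) We have $|o|^2\le2\log(1/\gamma(Q))$, and at most $4\Lambda$ eigenvalues of $\Sigma$ are below $1/4$. The ball with center $o$ and radius $\gamma(Q)$ is contained in $Q$.*

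*(b) If $0\le t\le c\Lambda^{-4}$, then $\gamma(Q_t)\ge\gamma(Q)/2$.*

*Proof.* The conditional law has Kullback–Leibler divergence $\log(1/\gamma(Q))$ from $\gamma$. Since Gaussian laws maximize entropy for a given covariance,
$$2\log(1/\gamma(Q))\ge|o|^2+\sum_j(\lambda_j-1-\log\lambda_j),$$
where the $\lambda_j$ are the eigenvalues of $\Sigma$. This gives the first two claims. The distance from $X$ to a bounding hyperplane has conditional density at most $1/(\sqrt{2\pi}\,\gamma(Q))$. Its mean is therefore at least $\gamma(Q)$, which completes (a).

For (b), let $t_0=c_1/\Lambda$ for a small constant $c_1$, and let $\pi$ be the nearest-point map onto $Q_{t_0}$. Put $\rho=X-\pi(X)$ and $A=\mathbb E|\rho|^2$. Almost everywhere, the derivative of $\rho$ is the orthogonal projection onto a subspace that contains $\rho$ and is spanned by facet normals. Denote its dimension by $N$. Gaussian integration by parts, as in the degrees-of-freedom formula of [17], gives
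$$\mathbb EN=\mathbb E[X\cdot\rho].$$

Let $\chi$ be the maximum of $|\Pi_SX|^2/\dim S$ over the non-zero subspaces $S$ spanned by facet normals. There are at most $M^j$ such subspaces of dimension $j$, so chi-square tail bounds give $\|\chi\|_2\le C\Lambda$. We have $|X\cdot\rho|\le\sqrt{\chi N}\,|\rho|$. The Cauchy–Schwarz inequality and concentration of the 1-Lipschitz function $|\rho|$ now yield
$$\mathbb EN\le\mathbb E[\chi|\rho|^2]\le C\Lambda(1+A).\tag{A.1}$$

Let $X-\rho_0$ be the point of $Q$ nearest to $X$. Gaussian concentration gives $\mathbb E|\rho_0|^2\le C\Lambda$. The point $o+(1-t_0)(X-\rho_0-o)$ belongs to $Q_{t_0}$, so the variational inequality for $\pi$ gives
$$|\rho|^2\le|\rho|(|\rho_0|+|o|)+t_0\,X\cdot\rho .$$
Taking expectations, we get $A\le C\sqrt{\Lambda A}+Cc_1(1+A)$. For small $c_1$, it follows that $A\le C\Lambda$, and then $\mathbb EN\le C\Lambda^2$ by (A.1). Consequently, on a set of measure at least $1/2$,
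$$N\le C\Lambda^2,\qquad|\rho|^2\le C\Lambda,\qquad|X\cdot\rho|\le C\Lambda^2 .$$

Consider the map $x\mapsto\pi(x)+\kappa(x-\pi(x))$, where $\kappa=e^{-C_1\Lambda}$ and $C_1$ is a large constant. It is injective and piecewise affine, with Jacobian $\kappa^N$. On the set above, it changes the Gaussian density by a factor of at least $e^{-C\Lambda^2}$. By (a), it sends this set into
$$Q_{t_0}+(t_0/2)(Q-o)=Q_{t_0/2}.$$
Hence $\gamma(Q_{t_0/2})\ge e^{-C\Lambda^3}$. By Prékopa's theorem, $\log\gamma(Q_t)$ is concave in $t$. Therefore $\gamma(Q_t)\ge e^{-Ct\Lambda^4}\gamma(Q)$ for $t\le t_0/2$, which proves (b). ∎

The next result is the source of low dimensionality in Section 2. It places no restriction on the lengths of the gradients, and its conclusion is linear in the tolerance $w$.

**Proposition A.2.** *Let $F_1,\dots,F_m$ be affine functions, let $w>0$, and let $q\ge\max(C,\log m)$ be an integer. There is a family $\mathcal S$ of at most $\exp(q^3)$ subspaces, each of dimension at most $q^3$, with the following property. With probability at least $1-e^{-q}$, some $S\in\mathcal S$ satisfies*
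$$\operatorname{dist}(\nabla F_j,S)\le q^9w\qquad\text{for all }j\text{ with }F_j(X)\ge\max_iF_i(X)-w .$$

*Proof.* We may assume that the functions are distinct, and we ignore null sets. Put $\Lambda=4q^2$ and $t=c\Lambda^{-4}$. Start from the cells $\{F_i=\max_jF_j\}$. Within the $i$th cell, write $\Delta_j=F_i-F_j\ge0$.

We process a cell $Q$ as follows. If $\gamma(Q)<e^{-\Lambda}$, discard it. Otherwise, let $o$ and $\Sigma$ be as in Lemma A.1, and call $j$ *small* if $\Delta_j(o)\le w/t$. Let $S_Q$ be spanned by $\nabla F_i$ and the eigenvectors of $\Sigma$ with eigenvalues below $1/4$. Its dimension is at most $4\Lambda+1\le q^3$.

For small $j$, the conditional law of $\Delta_j$ is log-concave, is supported on $[0,\infty)$, and has mean at most $w/t$. Its standard deviation is thus at most $Cw/t$. It follows that
$$\operatorname{dist}(\nabla F_j,S_Q)\le Cw/t\le q^9w .$$

Call $x\in Q$ *settled* if every $j$ with $\Delta_j(x)\le w$ is small. At such a point the conclusion holds with $S=S_Q$. On $Q_t$ we have $\Delta_j\ge t\Delta_j(o)$, so all points of $Q_t$ are settled. Divide the unsettled points into at most $m$ new cells, according to the first index $j$ that is not small and has $\Delta_j\le w$.

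Every cell obtained in this way is cut out by inequalities of the forms $\Delta_j\ge0$, $\Delta_j\le w$ and $\Delta_j>w$. It is therefore an intersection of at most $3m$ halfspaces. By Lemma A.1(b), at least half of the measure of each retained cell is settled.

Carry out $2q$ rounds. At most $e^{3q^2}$ cells are processed. The discarded mass is at most $e^{-q^2}$, and the mass that remains unsettled is at most $4^{-q}$. The subspaces $S_Q$ form the required family. ∎

## Appendix B: Connection between boundary layers and conditional variance

**Lemma B.1.** *In the setting of the proof of Proposition 2.3, inequality (2.2) holds.*

*Proof.* All probabilities are conditional on $\mathcal A_U$. The remaining Gaussian variables are $z=\Pi_{U^\perp}G$ and the coordinate $u$ of $G$ along $\Pi_U\omega$. If $\Pi_U\omega=0$, let $u$ be an independent standard normal variable. Put $\alpha_t(u)=\mathbb P\{E_t\mid u\}$. This function is non-decreasing in $t$ and log-concave in $(u,t)$, and $V=4\,\mathbb E[\alpha_0(1-\alpha_0)]$.

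We first show that, for every $u$ and $0<t\le1/L$,
$$\alpha_t-\alpha_{-t}\le CtL(1-\alpha_t)+me^{-L}.\tag{B.1}$$
This is a version of Nazarov's surface area bound; see [14]. Constraints with $r_i=0$ do not depend on $z$ or $t$. We may assume that they hold and that some $r_i$ is positive. Then $E_t=\{\max_i\xi_i\le t\}$, where the $\xi_i=F_i^\omega(X)/(\sigma r_i)$, $r_i>0$, are normal with unit variance. Let $i^*$ be the first maximizing index.

If $|\mathbb E\xi_i|>L$, then $\mathbb P\{|\xi_i|\le t\}\le e^{-L}$. Otherwise, $\mathbb P\{|\xi_i|\le t\}\le CtL\,\mathbb P\{\xi_i>t\}$. Given the part of $z$ that is independent of $\xi_i$, the event $\{i^*=i\}$ is increasing in $\xi_i$. In the second case, it follows that
$$\mathbb P\{i^*=i,\ |\xi_i|\le t\}\le CtL\,\mathbb P\{i^*=i,\ \xi_i>t\}.$$
Summing over $i$ proves (B.1).

Let $B=\{u\in[-L,L]:\alpha_0(u)\ge1/2\}$, which is a closed interval, and put $B'=[-L,L]\setminus B$. The region $|u|>L$ has probability at most $e^{-L}$. By (B.1), the contribution of $B$ to $\mathbb E[\alpha_t-\alpha_{-t}]$ is at most $CtLV+me^{-L}$.

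Suppose that $B$ is non-empty. By (B.1), we have $\alpha_{-t_0}\ge1/4$ on $B$, where $t_0=c/L$. For $u\in B'$, let $u^*$ be the nearest point of $B$, and put $u'=(1-s)u+su^*$ with $s=2t/t_0$. Since $(1-s)t-st_0\le-t$, log-concavity gives
$$\alpha_{-t}(u')\ge\alpha_t(u)^{1-s}\alpha_{-t_0}(u^*)^s\ge4^{-s}\alpha_t(u).$$
The map $u\mapsto u'$ sends each component of $B'$ into itself and has derivative $1-s$. It changes the normal density by a factor of at least $e^{-2sL^2}$. Therefore
$$\mathbb E[\alpha_{-t}1_{B'}]\ge(1-CtL^3)\,\mathbb E[\alpha_t1_{B'}].$$
The contribution of $B'$ is thus at most $CtL^3\,\mathbb E[\alpha_01_{B'}]\le CtL^3V$.

Finally, suppose that $B$ is empty. Then $\mathbb P\{E_0\}\le V/2+e^{-L}$. Because $a_i\cdot\omega=1$ and $r_i\le L^3$, translating $G$ by $-2tL^3\omega$ sends $E_t$ into $E_{-t}$. This translation does not change the conditioning variables. Where $|\omega\cdot G|\le L$, it changes the density by a factor of at least $e^{-CtL^4}$. Hence
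$$\mathbb P\{E_{-t}\}\ge e^{-CtL^4}\bigl(\mathbb P\{E_t\}-e^{-L}\bigr).$$
Together with $\mathbb P\{E_{-t}\}\le\mathbb P\{E_0\}$, this gives (2.2). ∎
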